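\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
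\newcommand{\sgn}{\operatorname{sgn}}
\allowdisplaybreaks[2]

\begin{document}
\title[Soliton gases and thermalization for the Benjamin--Ono equation]
{Soliton gases of arbitrary density and generalized thermalization
for the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that multiphase solutions of the Benjamin--Ono equation with
independent uniform phases have a thermodynamic limit, and that this
limit depends only on the limiting density of states. No assumption is
made on the arrangement of the spectral bands, and every density of
states with finite energy per unit length is attained. As a consequence
we prove generalized thermalization on large circles: nonresonant $L^2$
waves of any amplitude relax on average to the soliton gas having their
density of states, and Gaussian random waves relax to it in law.

The proof replaces the spectral bands one short interval at a time.
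Averaging over the phases in such an interval turns a unitary scattering
matrix into a contraction, and the error of the replacement is bounded
by the second eigenvalue of its defect. A variance estimate for
Lee--Yang polynomials shows that these errors have a vanishing sum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
This work concerns real solutions of the Benjamin--Ono (BO) equation
\begin{equation}\label{eq:BO}
 \partial_tu-\partial_x|D_x|u+\partial_x(u^2)=0,\qquad (t,x)\in\R^2,
\end{equation}
that carry a positive amount of energy per unit length. Here $|D_x|$ is
the Fourier multiplier with symbol $|\xi|$. The equation models long
internal waves in deep water \cite{Benjamin,Ono}. It is globally well
posed in $H^s$, $s>-\frac12$, on the circle \cite{GKT} and on the line
\cite{KLV}, and Wang \cite{Wang} recently treated smooth bounded data.

The long-time behavior of localized solutions is now well understood.
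Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for
decaying data, and Pan and Tian \cite{PT} obtained it in $H^s\cap L^1$
with infinitely many solitons. Frank and Read \cite{FR} constructed the
inverse scattering transform on all of $L^2$ and deduced a modified
resolution. When the wave fills the line, the solitons cannot separate,
and resolution has to be replaced by a statistical statement. Two
predictions play this role for integrable equations.

The first underlies the definition of a dense soliton gas. Extending
Zakharov's dilute gas \cite{Z71}, El, Krylov, Molchanov and Venakides
\cite{EKMV} and El \cite{El} proposed to take an $N$-phase solution with
independent uniform phases, and to let $N\to\infty$ in such a way that
the density of states converges. The limit should be a stationary random
solution labelled by that density; see the review \cite{Suret}. Kinetic
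theory is derived from the limit of the spectral data, while the
existence of the limiting field is left aside, as in \cite{EKPZ}.
The second prediction is that a random wave relaxes to a statistically
stationary state, called integrable turbulence in \cite{Z09}, which
remembers only the conserved densities of the initial state. This is
the generalized Gibbs ensemble hypothesis \cite{RDYO,DM}.

A deterministic KdV gas was constructed by Girotti, Grava, Jenkins and
McLaughlin \cite{GGJM}. For BO, Pan and Tian \cite{PT} introduced a
compact space $\mathcal X_B$ of local limits of multisolitons, with an
action of continuous norming data, and constructed finite-band and
one-sided gases in it. In both families the density of states takes its
maximal value $1/2\pi$ on the whole of its support. Moll \cite{Moll}
related the multiphase solutions of Dobrokhotov and Krichever \cite{DK}
to the periodic Lax spectrum, and Tzvetkov \cite{Tz} built invariant
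measures on a fixed circle from the Birkhoff coordinates of G\'erard and
Kappeler \cite{GK}. For weakly nonlinear Gaussian data on a large circle,
Alama Bronsard, Hern\'andez and Staffilani \cite{AHS} showed that the
solution follows the linear flow up to the kinetic time, modulo
logarithms.

These results leave two questions open. Does the random gas exist at a
density strictly between $0$ and $1/2\pi$, and is it independent of the
way in which the bands approximate that density? Do BO waves relax to
it? The difficulty comes from nonlocality. The multiphase solution is
given by the determinant of a Cauchy matrix with random phases, of the
kind studied by Bogomolny, Giraud and Schmit \cite{BGS}. Its entries
decay only like $1/|j-k|$, so the bands interact at every scale.

We answer both questions affirmatively, the second on circles whose
length tends to infinity.

\subsection{Main results}\label{subsec:main}
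The Lax operator is $L_u=-i\partial_x-\Pi(u\,\cdot)$, where $\Pi$ is the
projection onto nonnegative frequencies. A \emph{band set} is a finite
union $\Sigma$ of disjoint intervals $I_j=[p_j,q_j]$, $1\le j\le N$,
numbered from left to right, with $K_j=q_j-p_j>0$. Write
$I_A=\bigcup_{j\in A}I_j$. For disjoint sets $A,B\subset\R$, put
\[
 \gamma_B(a)=\frac12\int_B\frac{db}{(a-b)^2},\qquad
 [A,B]=\int_A\gamma_B(a)\,da.
\]
For $z\in\C^N$ and a complex continuous function $\gamma$ on $\Sigma$,
define
\begin{equation}\label{eq:tau}
 \tau_\Sigma(z;\gamma)=\sum_{A\subset\{1,\dots,N\}}
 e^{-[I_A,\Sigma\setminus I_A]}
 \prod_{j\in A}\bigl(-z_je^{-\int_{I_j}\gamma}\bigr).
\end{equation}
A \emph{finite-band set} is a set $E=\Sigma\cup[\lambda_*,\infty)$ with
$\lambda_*>q_N$. Put $\gamma_*(a)=\frac1{2(\lambda_*-a)}$. For phases
$|z_j|=1$, the multiphase solution with spectrum $E$ is
\begin{equation}\label{eq:uE}
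 u_E(t,x)=|\Sigma|-\lambda_*-2\Ima\partial_x\log
 \tau_\Sigma\bigl(z;\gamma_*-i(x+2ta)\bigr),
\end{equation}
where $a$ denotes the variable in $\Sigma$. Unless stated otherwise, the
phases are independent and uniform on the unit circle, and $\E$ denotes
expectation.

Let $\cH$ be the real space $L^2(\R,dx/\pi(1+x^2))$, and let $\cS$ be the
set of translation invariant probability measures on $\cH$ with finite
second moment. With the Wasserstein distance $W_2$, the space $\cS$ is
complete. We write $\G_E\in\cS$ for the law of $u_E(0,\cdot)$.

Let $\cD$ consist of the measurable functions $\theta:\R\to[0,1]$,
identified almost everywhere, for which $e(\theta)<\infty$, where
\[
 m(\theta)=\int_\R(\theta-\one_{\R_+})\,d\lambda,\qquad
 e(\theta)=2\int_\R|\lambda|\,|\theta-\one_{\R_+}|\,d\lambda.
\]
The density of states is $\theta/2\pi$. We say that $\theta_n\to\theta$
in $\cD$ if $\theta_n\rightharpoonup\theta$ weak-$*$ in $L^\infty$ and
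$e(\theta_n)\to e(\theta)$. Given weak-$*$ convergence, the second
condition means that the tails of the integrals $e(\theta_n)$ are
uniformly small. This topology is metrizable, $m$ is continuous, and
the indicators of finite-band sets are dense. They remain dense if the
widths $K_j$ are required to be commensurate.

As in \cite{PT}, $\mathcal X_B$ is the closure in $C^\infty_{\rm loc}(\R)$
of the multisolitons whose Lax eigenvalues lie in $[-B,0)$. Our first
theorem constructs the gas.

\begin{theorem}[The thermodynamic limit]\label{thm:gas}
There is a continuous injective map $\theta\mapsto\G_\theta$ from $\cD$
to $\cS$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $E_n$ be finite-band sets. The laws $\G_{E_n}$ converge in
$\cS$ if and only if $\one_{E_n}$ converges in $\cD$. If
$\one_{E_n}\to\theta$, then
\[
 \G_{E_n}\longrightarrow\G_\theta.
\]
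In this case $u_{E_n}$ converges in law in $L^2_{\rm loc}(\R^2)$ to a
random distributional solution of \eqref{eq:BO}. This solution is
stationary in $t$ and $x$, its law depends only on $\theta$, and its
mean and mean square are $m(\theta)$ and $e(\theta)$.
\item Suppose that $\theta=0$ on $(-\infty,-B)$ and $\theta=1$ on
$(0,\infty)$. Then $\G_\theta$ is carried by $\mathcal X_B$ and is
invariant under the BO flow and the continuous norming action of
\cite{PT}. For every $\varphi\in C_c((-\infty,0))$, almost surely,
\[
 \lim_{R\to\infty}\frac1{2R}
 \Tr\bigl(\one_{[-R,R]}\varphi(L_u)\one_{[-R,R]}\bigr)
 =\frac1{2\pi}\int\varphi\,\theta\,d\lambda.
\]
\end{enumerate}
\end{theorem}

\begin{re}
The finite-band gases of \cite[Theorem~1.6(i)]{PT} correspond to
$\theta=\one_E$. Theorem~\ref{thm:gas} allows every measurable $\theta$
in $\cD$, with no smallness assumption. Only weak convergence is
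required. Equally spaced, randomly spaced and hierarchically clustered
bands therefore produce the same gas.
\end{re}

We turn to relaxation. Let $u\in L^2(\R/\ell\Z)$ be real, put
$K=2\pi/\ell$, and let $\lambda_0<\lambda_1<\cdots$ be the eigenvalues of
$L_u$ on the periodic Hardy space. Set
\[
 E(u)=\bigcup_{k\ge0}[\lambda_k,\lambda_k+K],\qquad
 \omega_k=K\sum_{j<k}(2\lambda_j+K).
\]
The $\ell$-periodic potentials with the same eigenvalues as $u$ form a
compact torus \cite{GK}, whose Haar measure is the \emph{Liouville
measure} of $u$. We call $u$ \emph{nonresonant} if the frequencies
$\omega_k$ with $\lambda_k-\lambda_{k-1}>K$ are rationally independent.
Such potentials contain a dense $G_\delta$ set.

Let $\Q_u\in\cS$ be the law of a uniformly random translate of $u$.
Proposition~\ref{prop:dos} provides a continuous map
$\Theta:\cS\to\cD$ with $\Theta(\Q_u)=\one_{E(u)}$. For a bounded
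stationary field with law $\Q$, the function $\Theta(\Q)/2\pi$ is the
usual mean density of states.

\begin{theorem}[Generalized thermalization]\label{thm:therm}
Let $f:\cH\to\R$ be bounded and continuous.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The Liouville measure of every real periodic $u\in L^2_{\rm loc}$
is $\G_\theta$ with $\theta=\one_{E(u)}$.
\item Let $u_n(t)$ be periodic $L^2$ solutions of \eqref{eq:BO} with
nonresonant data, and suppose that $\Q_{u_n(0)}\to\Q$ in $\cS$. Then
\[
 \lim_{n\to\infty}\lim_{T\to\infty}\frac1T\int_0^Tf(u_n(t))\,dt
 =\int f\,d\G_{\Theta(\Q)}.
\]
\item Let $\sigma\in L^1(0,\infty)$ be positive almost everywhere, and
let $\Q$ be the centered stationary Gaussian law with covariance
$2\int_0^\infty\sigma(\xi)\cos(\xi x)\,d\xi$. Let $u_\ell(t)$ be the
$\ell$-periodic solution with
\[
 u_\ell(0,x)=2\Rea\sum_{k\ge1}
 \Bigl(\int_{(k-1)K}^{kK}\sigma\Bigr)^{1/2}g_ke^{ikKx},
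\]
where the $g_k$ are independent standard complex Gaussians. Then
\[
 \lim_{\ell\to\infty}\lim_{t\to\pm\infty}\E f(u_\ell(t))
 =\int f\,d\G_{\Theta(\Q)}.
\]
\end{enumerate}
\end{theorem}

\begin{re}
Part~(ii) applies to every ergodic $\Q\in\cS$: periodize long pieces of
a typical sample and perturb them slightly. Part~(i) and the continuity
of $\theta\mapsto\G_\theta$ also give the equivalence of ensembles. Any
mixtures of Liouville measures for which $\one_{E(u)}\to\theta$ in
probability converge weakly to $\G_\theta$, whatever the statistics of
the individual actions. In this sense $\G_\theta$ is the generalized
Gibbs ensemble with density of states $\theta/2\pi$.
\end{re}

\begin{re}
The estimates of \cite{AHS} concern small amplitudes and times below
the kinetic scale, whereas Theorem~\ref{thm:therm} concerns fixed
amplitude and infinite time. Time tends to infinity before the length
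does. We do not treat the opposite order of limits, and we make no
claim about the ergodicity of $\G_\theta$.
\end{re}

\subsection{Plan of the proofs}
We attach finitely many auxiliary bands to $\Sigma$ and encode the
solution in a unitary matrix $S(z)$ of fixed size, holomorphic in the
phases. We then exchange two band sets one interval of length $\eps$ at
a time, following Lindeberg's method \cite{Lindeberg}. Holomorphic
functions of $S$ are averaged over the phases of an interval by setting
those phases to zero. This is the device behind Lloyd's model
\cite{Lloyd} and the Poisson kernel of scattering theory \cite{MPS}.
We show that it computes the average of every polynomial in $S$ and
$\overline S$, up to an error bounded by the second eigenvalue $t_2$ of
the defect $1-T^*T$ of the averaged matrix $T$.

There are about $1/\eps$ intervals, so we need $t_2=o(\eps)$. A partial
fraction identity bounds $t_2$ by the total length of the gaps in the
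interval. This suffices where $\theta=1$. Where $\theta<1$, we express
the relevant quantity through ratios of Lee--Yang polynomials \cite{LY}.
Its logarithm has a negative drift of order $\log(1/\eps)$ and
fluctuations of order $\sqrt{\log(1/\eps)}$.

Section~\ref{sec:det} contains the determinant identities and the
variance estimate. Sections~\ref{sec:scatt} and~\ref{sec:replace} prove
the limit for bands in a fixed compact interval, and
Section~\ref{sec:cutoff} removes this restriction.
Theorems~\ref{thm:gas} and~\ref{thm:therm} are proved in
Sections~\ref{sec:dos} and~\ref{sec:therm}.

\section{The multiphase determinant and the periodic Lax operator}
\label{sec:det}
\subsection{Cauchy matrices}
Let $\Gamma$ be a band set with $M$ bands, and put
$\Delta(\mu)=\prod_j(\mu-p_j)(\mu-q_j)$. For a polynomial $P$, write
$P^\#(\mu)=\overline{P(\bar\mu)}$. If $\deg P\le M-1$, set
\[
 \alpha_j=\frac{(-1)^{M-j}P(p_j)}{|\Delta'(p_j)|^{1/2}},\qquad
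 \beta_j=\frac{(-1)^{M-j}P(q_j)}{|\Delta'(q_j)|^{1/2}}.
\]
The linear conditions that we impose below on these values are those
defining the Baker--Akhiezer function in \cite{DK}.

\begin{lemma}\label{lem:cauchy}
One has
\begin{equation}\label{eq:pf}
 \cF(\mu):=\frac{P(\mu)P^\#(\mu)}{\Delta(\mu)}
 =\sum_{j=1}^M\left(\frac{|\beta_j|^2}{\mu-q_j}
 -\frac{|\alpha_j|^2}{\mu-p_j}\right).
\end{equation}
Moreover $\beta=U\alpha$, where $U$ is the orthogonal matrix
\begin{equation}\label{eq:U}
 U_{jk}=\frac{\sqrt{K_jK_k}}{q_j-p_k}
 \exp\left(\frac12\int_{\Gamma\setminus I_j}\frac{db}{q_j-b}
 -\frac12\int_{\Gamma\setminus I_k}\frac{db}{p_k-b}\right).
\end{equation}
Its principal minors are $\det U_{AA}=e^{-[I_A,\Gamma\setminus I_A]}$.
\end{lemma}
\begin{proof}
Since $\Delta'(q_j)>0>\Delta'(p_j)$, formula \eqref{eq:pf} is the partial
fraction expansion. Its left side is $O(\mu^{-2})$, so
$|\alpha|=|\beta|$. Lagrange interpolation at the points $p_k$ gives
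\eqref{eq:U}. In Cauchy's determinant formula for $U_{AA}$, each
$j\in A$ contributes $U_{jj}=e^{-[I_j,\Gamma\setminus I_j]}$, and each
pair $j<k$ in $A$ contributes
\[
 \frac{(q_k-q_j)(p_k-p_j)}{(p_k-q_j)(q_k-p_j)}=e^{2[I_j,I_k]}.\qedhere
\]
\end{proof}

Thus $\tau_\Gamma(z;0)=\det(1-U\diag(z))$. It follows that
$\tau_\Sigma(z;\gamma)\ne0$ whenever $|z_j|\le1$ and $\Rea\gamma>0$. We
write $\Psi_\Sigma(\gamma)=\log\tau_\Sigma(z;\gamma)$ for the branch that
vanishes at $z=0$, and $\partial_\eta$ for differentiation in $\gamma$
in the direction $\eta$.

The same use of Cauchy's formula identifies \eqref{eq:uE}, for
$\lambda_*=0$, with the determinant solution of \cite[Theorem~8.1]{PT},
where $z_j=-e^{-i\Phi_j}$. Other values of $\lambda_*$ are obtained by a
Galilean transformation. By that theorem, $u_E$ is a smooth solution of
\eqref{eq:BO}, the spectrum of $L_{u_E(t)}$ on the line is $E$, and
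\begin{equation}\label{eq:bound}
 0\le u_E+\lambda_*\le4(\lambda_*-p_1).
\end{equation}

\begin{re}\label{re:gap}
Split a band into two parts $I',I''$ by a gap whose length tends to
zero. Then $[I',I'']\to\infty$, so the terms of \eqref{eq:tau} that
separate $I'$ from $I''$ disappear. The polynomial converges to the
original one with $z_j=-z'z''$, and this phase is again uniform.
Together with continuity in the endpoints, this allows us to remove
finitely many prescribed points from a band set, with an arbitrarily
small effect on the laws of $\tau_\Sigma$ and $u_E$.
\end{re}

\subsection{A variance estimate}
Products and exponentials of vectors are taken componentwise.

\begin{lemma}\label{lem:var}
Let $D$ be a polynomial of degree at most one in each of $N$ variables,
with no zero in the open unit polydisk. Let $c,\kappa_j>0$, and let
$A,B\in\C^N$ satisfy
\[
 \Rea A_j\ge c\kappa_j,\qquad \Rea B_j\ge c\kappa_j,\qquad
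 |A_j-B_j|\le\kappa_j.
\]
Then, for a holomorphic branch of $\log D$ on the polydisk,
\[
 \E\bigl|\log D(ze^{-A})-\log D(ze^{-B})\bigr|^2
 \le\frac1{2c}\sum_j\kappa_j.
\]
\end{lemma}
\begin{proof}
For $s\ge0$, expand
\[
 F_s(z)=\log D(ze^{-A-s\kappa})-\log D(ze^{-B-s\kappa})
 =\sum_{\nu\ne0}c_\nu(s)z^\nu.
\]
Since $c_\nu(s)=c_\nu(0)e^{-s\nu\cdot\kappa}$, we have
\[
 \E|F_0|^2=2\int_0^\infty\sum_j\kappa_j
 \sum_\nu\nu_j|c_\nu(s)|^2\,ds.
\]
Fix $j$ and write $D(w)=D(w|_{w_j=0})(1-\rho(w))$. The function $\rho$ is
linear in $w_j$ and maps the polydisk into the unit disk, because $D$
has no zero there. Up to a term independent of $z_j$, the function $F_s$
equals $\log(1-\rho_1)-\log(1-\rho_2)$, where $\rho_1$ and $\rho_2$ are
the values of $\rho$ at the two arguments. Hence
\[
 \sum_\nu\nu_j|c_\nu(s)|^2
 =\E\sum_{n\ge1}\frac{|\rho_1^n-\rho_2^n|^2}{n}
 =\E\log\frac{|1-\rho_1\bar\rho_2|^2}{(1-|\rho_1|^2)(1-|\rho_2|^2)}.
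\]
The last fraction is an increasing function of the hyperbolic distance
between $\rho_1$ and $\rho_2$. Apply the Schwarz--Pick lemma to
$\xi\mapsto\rho(ze^{-\xi})$ on the product of the right half-planes. The
fraction is at most
\[
 1+\max_l\frac{|A_l-B_l|^2}
 {4(\Rea A_l+s\kappa_l)(\Rea B_l+s\kappa_l)}
 \le1+\frac1{4(c+s)^2}.
\]
Use $\log(1+x)\le x$ and integrate in $s$.
\end{proof}

Taking $\kappa_j=K_j\|\gamma-\gamma'\|_\infty$ and letting
$\gamma'\to\gamma$ in the direction $\eta$, we obtain
\begin{equation}\label{eq:var}
 \E|\partial_\eta\Psi_\Sigma(\gamma)|^2
 \le\frac{|\Sigma|\,\|\eta\|_\infty^2}{2y}
 \qquad\text{if }\Rea\gamma\ge y>0.
\end{equation}

\subsection{The periodic Lax operator}
Let $\langle\cdot\rangle$ denote the mean over a period. We use the
following results of G\'erard and Kappeler \cite{GK}, after scaling and
a Galilean transformation.

\begin{prop}\label{prop:GK}
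On the real $\ell$-periodic $L^2$ potentials with a given mean, there
is a homeomorphism $u\mapsto(\zeta_k)_{k\ge1}$ onto the space
$\{\sum_kk|\zeta_k|^2<\infty\}$ such that
\[
 \lambda_j=jK-\langle u\rangle-\sum_{k>j}|\zeta_k|^2.
\]
The BO flow is $\zeta_k\mapsto e^{i\omega_kt}\zeta_k$. With
$\theta=\one_{E(u)}$, one has
\begin{equation}\label{eq:trace}
 \langle u\rangle=m(\theta),\qquad \langle u^2\rangle=e(\theta),
\end{equation}
and, if $u$ is continuously differentiable,
\begin{equation}\label{eq:energy}
 \int\lambda^2(\theta-\one_{\R_+})\,d\lambda
 =\bigl\langle\tfrac13u^3-\tfrac12u|D_x|u\bigr\rangle.
\end{equation}
\end{prop}
Here \eqref{eq:trace} and \eqref{eq:energy} are the formulas of \cite{GK}
for the $L^2$ norm and the Hamiltonian in terms of the actions,
rewritten as integrals over the intervals $[\lambda_j,\lambda_j+K]$.

For bounded $u$ on the line and $\varphi\in C_c(\R)$, put
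$N_\varphi(u)=\Tr(\one_{[0,1]}\varphi(L_u)\one_{[0,1]})$, with
$\varphi(L_u)$ extended by zero outside the Hardy space. If $u$ is
periodic, the Floquet decomposition represents $L_u$ as the direct
integral of the periodic operators $L_u+s$, $0\le s<K$. Its spectrum on
the line is therefore $E(u)$, and
\begin{equation}\label{eq:floquet}
 \int N_\varphi\,d\Q_u=\frac1{2\pi}\int_{E(u)}\varphi.
\end{equation}
In particular, if all the widths $K_j$ of a finite-band set $E$ are
multiples of $K$, then $u_E(t)$ is $\ell$-periodic and $E(u_E(t))=E$.

\section{Scattering matrices and their defects}\label{sec:scatt}
Fix a compact interval $H$ and $k\ge2$ disjoint compact intervals
$\Lambda_1,\dots,\Lambda_k$ that do not meet $H$. We call them
\emph{leads}, and write $\Lambda$ for their union. For a band set
$\Sigma\subset H$, apply Lemma~\ref{lem:cauchy} to
$\Gamma=\Sigma\cup\Lambda$.

Prescribe $\alpha_\Lambda\in\C^k$ and impose $\alpha_j=z_j\beta_j$ on the
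bands of $\Sigma$. With $Z=\diag(z)$, the solution satisfies
$\beta_\Lambda=S(z)\alpha_\Lambda$, where
\begin{equation}\label{eq:S}
 S(z)=U_{\Lambda\Lambda}
 +U_{\Lambda\Sigma}Z(1-U_{\Sigma\Sigma}Z)^{-1}U_{\Sigma\Lambda}.
\end{equation}
Since $\det(1-U_{\Sigma\Sigma}Z)=\tau_\Sigma(z;\gamma_\Lambda)$, the
matrix $S$ is holomorphic near the closed polydisk. Orthogonality of
$U$ gives
\begin{equation}\label{eq:flux}
 |\alpha_\Lambda|^2-|S(z)\alpha_\Lambda|^2
 =\sum_{I_j\subset\Sigma}(1-|z_j|^2)|\beta_j|^2.
\end{equation}
So $S$ is unitary on the torus and a contraction on the polydisk. By
the Schur complement formula,
\[
 \det\bigl(1-U\diag(z,z')\bigr)
 =\tau_\Sigma(z;\gamma_\Lambda)\det\bigl(1-S(z)\diag(z')\bigr).
\]
Comparing coefficients in $z'$ gives, for $A\subset\{1,\dots,k\}$ and
$\Lambda_A=\bigcup_{i\in A}\Lambda_i$,
\begin{equation}\label{eq:minor}
 \det S_{AA}(z)=e^{-[\Lambda_A,\Gamma\setminus\Lambda_A]}\,
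 \frac{\tau_\Sigma(z;\gamma_\Lambda-2\gamma_{\Lambda_A})}
 {\tau_\Sigma(z;\gamma_\Lambda)}.
\end{equation}

\subsection{Averages determined by analyticity}
For a contraction $T$, let $t_1(T)\ge t_2(T)\ge\cdots$ be the eigenvalues
of $1-T^*T$. A random unitary matrix $S$ \emph{represents} $T$ if
$\E h(S)=h(T)$ for every holomorphic polynomial $h$.

\begin{lemma}\label{lem:represent}
Let $f$ be a polynomial in the entries of a $k\times k$ matrix and their
conjugates. If $S$ and $S'$ represent $T$ and $T'$, then
\[
 |\E f(S)-\E f(S')|\le C_f\bigl(t_2(T)+\|T-T'\|\bigr).
\]
\end{lemma}
\begin{proof}
Multiplication on the left and right by fixed unitary matrices
preserves the degree of $f$ and keeps its coefficients bounded. We may
therefore assume that $T=\diag(\sqrt{1-t_i(T)})$. Write an arbitrary
unitary matrix as
\[
 X=\begin{pmatrix}s&b\\c&1+d\end{pmatrix},\qquad
 \delta(X)^2=\|b\|_2^2+\|d\|_2^2=2\sum_{i\ge2}(1-\Rea X_{ii}),
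\]
where $s$ is a scalar. Unitarity gives $\|c\|_2=\|b\|_2$ and, with errors
$O(\delta^2)$,
\begin{equation}\label{eq:relations}
 s\bar s=1,\qquad \bar sb=-c^*,\qquad \bar sc=-b^*,\qquad d=-d^*.
\end{equation}
Modulo $O(\delta^2)$, every monomial is zero or reduces to $s^n\xi$,
$\bar s^n\xi$ or a conjugate of these, where $\xi$ is $1$ or an entry of
$b$, $c$ or $d$. The first is holomorphic. For $n\ge1$, the second is
antiholomorphic modulo $O(\delta^2)$ by \eqref{eq:relations}. Thus
\[
 f=h_1+\overline{h_2}+O(\delta^2)
\]
on the unitary group, with holomorphic polynomials $h_1,h_2$ whose
degrees and coefficients are bounded in terms of $f$. The averages of
$h_1$ and $h_2$ are their values at $T$ and $T'$. Finally,
$\E\delta(S)^2\le2kt_2(T)$ and
$\E\delta(S')^2\le2k(t_2(T)+\|T-T'\|)$.
\end{proof}

\subsection{The second eigenvalue of the defect}
The next proposition is the main estimate of the paper.

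\begin{prop}\label{prop:defect}
There are $C,\eps_0>0$, depending only on $H$ and $\Lambda$, with the
following property. Let $\Sigma\subset H$ be a band set, and let
$J\subset H$ be an interval of length at most $\eps\le\eps_0$. Assume
that each band is contained in $J$ or disjoint from it. Let $T$ be the
matrix $S(z)$ with $z_j=0$ for the bands in $J$, and with independent
uniform phases for the other bands. Then
\begin{equation}\label{eq:defect1}
 t_2(T)\le C|J\setminus\Sigma|,
\end{equation}
and, for every $a_0\in J$,
\begin{equation}\label{eq:defect2}
 \E\,t_2(T)\le\frac{C\eps\log(1/\eps)}{G^2},\qquad
 G=\int_{H\setminus\Sigma}\frac{da}{|a-a_0|+\eps}.
\end{equation}
\end{prop}
\begin{proof}
If $J$ contains no band, $T$ is unitary. Otherwise let $\mathcal J$ be
the set of indices of the bands in $J$, and let $\cR$ be that of the
other bands of $\Sigma$. Put $j_0=\max\mathcal J$ and $\lambda=q_{j_0}$.
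Call a solution $P$ of the conditions $\alpha_j=z_j\beta_j$
\emph{admissible} if $|\alpha_\Lambda|\le1$ and $P(\lambda)=0$. The last
requirement is one linear condition on $\alpha_\Lambda$. By
\eqref{eq:flux} and the min--max principle,
\[
 t_2(T)\le\sup_{P\ \rm admissible}\ \sum_{j\in\mathcal J}|\beta_j|^2.
\]
For admissible $P$, formula \eqref{eq:pf} reads
\begin{equation}\label{eq:F}
 \cF(\mu)=Q(\mu)
 +\sum_{j\in\cR}\frac{K_j|\beta_j|^2}{(\mu-p_j)(\mu-q_j)}+g(\mu),
 \qquad g(\mu)=\sum_{j\in\mathcal J}\frac{|\beta_j|^2}{\mu-q_j}.
\end{equation}
Here $Q$ collects the terms of the leads, so $|Q|+|Q'|\le C_0$ when
$\Rea\mu\in H$. The sum over $\cR$ is nonnegative on $J$. The function
$\cF$ vanishes at $\lambda$ and at each $p_j$, $j\in\mathcal J$, because
$PP^\#$ has a double zero at these points.

\emph{Step 1: the bound by the gaps.}
By \eqref{eq:F}, $g(p_j)\le C_0$ for all $j\in\mathcal J$. If
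$j\in\mathcal J$ and $\beta_j\ne0$, then $j<j_0$ and $g(q_j+0)=+\infty$.
So $g-C_0$ has a zero $\xi_j\in(q_j,p_{j+1}]$. Counting degrees gives
\[
 C_0-g(\mu)=C_0\prod_{j\in\mathcal J,\ \beta_j\ne0}
 \frac{\mu-\xi_j}{\mu-q_j}.
\]
The coefficient of $1/\mu$ at infinity yields
$\sum_{\mathcal J}|\beta_j|^2=C_0\sum_j(\xi_j-q_j)\le
C_0|J\setminus\Sigma|$. This proves \eqref{eq:defect1}.

\emph{Step 2: reduction to a complex point.}
Take the real part of $\cF(\lambda)-\cF(\lambda+i\eps)$ in \eqref{eq:F}.
The terms in $\cR$ contribute nonnegatively, since their moduli
decrease when $\lambda$ is replaced by $\lambda+i\eps$. For
$j\in\mathcal J\setminus\{j_0\}$, the number $s=\lambda-q_j$ lies in
$(0,\eps]$, so $\frac1s-\frac s{s^2+\eps^2}\ge\frac1{2\eps}$. Therefore
\begin{equation}\label{eq:complex}
 \sum_{j\in\mathcal J}|\beta_j|^2
 \le2\eps\left(C_0\eps+
 \max_{\mu=\lambda\pm i\eps}\frac{|P(\mu)|^2}{|\Delta(\mu)|}\right).
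\end{equation}
From now on, $\mu$ is one of the two points $\lambda\pm i\eps$.

\emph{Step 3: a second Lee--Yang polynomial.}
For each band $I_j$ of $\Gamma$ with $j\ne j_0$, let $x_j$ be the
endpoint farther from $\lambda$ and $y_j$ the nearer one. Let $V$ be the
space of polynomials of degree at most $M$ that vanish at $p_{j_0}$ and
$q_{j_0}$. It has dimension $M-1$ and contains the admissible
polynomials. For $R\in V$, the residue theorem applied to
$RR^\#/((\,\cdot-\lambda)\Delta)$ gives
\begin{equation}\label{eq:mixed}
 \sum_{j\ne j_0}\frac{|R(x_j)|^2}{|\Delta'(x_j)|\,|x_j-\lambda|}
 -\sum_{j\ne j_0}\frac{|R(y_j)|^2}{|\Delta'(y_j)|\,|y_j-\lambda|}\ge0.
\end{equation}
Indeed, the left side is the squared modulus of the coefficient of
degree $M$ of $R$.

For $w\in\C^{\cR}$, define $M-1$ functionals on $V$ by
\[
 \mathcal L_j(R)=R(x_j)-w_j
 \left|\frac{\Delta'(x_j)(x_j-\lambda)}
 {\Delta'(y_j)(y_j-\lambda)}\right|^{1/2}R(y_j)\quad(j\in\cR),
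\]
and $\mathcal L_j(R)=R(x_j)$ for the other $j\ne j_0$. Let $D(w)$ be their
determinant in a fixed basis. It has degree at most one in each $w_j$.
If all $|w_j|<1$ and all the functionals vanish on $R$, then
\eqref{eq:mixed} forces $R(y_j)=0$ for every $j\ne j_0$. Then $R$ has
$M+1$ zeros, so $R=0$. Thus $D$ has no zero in the open polydisk.

Now take
\[
 w_j=z_j^{\pm1}e^{-A_j},\qquad
 A_j=\frac12\int_{I_j}\frac{da}{|a-\lambda|},
\]
with the plus sign for the bands to the left of $\lambda$. The
conditions $\alpha_j=z_j\beta_j$ become $\mathcal L_j(P)=0$ for all bands
$j\ne j_0$ of $\Sigma$. For $j\in\mathcal J$ this uses $x_j=p_j$. Hence
\begin{equation}\label{eq:expand}
 P=\sum_{i\ \rm lead}P(x_i)P_i,\qquad |P(x_i)|^2\le|\Delta'(x_i)|,
\end{equation}
where $(P_j)$ is the basis of $V$ dual to $(\mathcal L_j)$.

Fix a lead $i$ and put $b(\xi)=(\xi-p_{j_0})(\xi-q_{j_0})$. Replace
$\mathcal L_i$ by evaluation at a point $\nu$. Compute the resulting
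determinant in the basis consisting of $b$ and the polynomials
$(\xi-\nu)\xi^nb(\xi)$, $0\le n\le M-3$. This basis is a unipotent
transform of the basis $\xi^nb(\xi)$, and only its first element is
nonzero at $\nu$. The determinant therefore has the form
\[
 b(\nu)\prod_{j\ne i,j_0}(x_j-\nu)\cdot
 D_i\Bigl(\Bigl(w_j\frac{y_j-\nu}{x_j-\nu}\Bigr)_{j\in\cR}\Bigr),
\]
with a polynomial $D_i$ independent of $\nu$. For $\nu=x_i$ it is $D(w)$.
Cramer's rule gives
\begin{equation}\label{eq:cramer}
 P_i(\mu)=P_i^0(\mu)\frac{D(wd)}{D(w)},\qquad
 P_i^0(\mu)=\frac{b(\mu)}{b(x_i)}
 \prod_{j\ne i,j_0}\frac{x_j-\mu}{x_j-x_i},
\end{equation}
where $d_j=\dfrac{(y_j-\mu)(x_j-x_i)}{(x_j-\mu)(y_j-x_i)}$.

\emph{Step 4: drift and fluctuations.}
Directly from the definitions,
\[
 \frac{|\Delta'(x_i)|\,|P_i^0(\mu)|^2}{|\Delta(\mu)|}
 =\frac{|x_i-y_i|\,|b(\mu)|}{|\mu-x_i|\,|\mu-y_i|\,|b(x_i)|}
 \prod_{j\ne i,j_0}\frac1{|d_j|}.
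\]
We have $|b(\mu)|\le2\eps^2$, and the leads are at a positive distance
$d_0$ from $H$. For a band of $\Sigma$ other than $I_{j_0}$,
\[
 \log\left|\frac{x_j-\mu}{y_j-\mu}\right|
 =\int_{I_j}\frac{|a-\lambda|}{|a-\mu|^2}\,da.
\]
The integral of this integrand over $H$ is at most $2\log(1/\eps)+C$,
and its integral over $H\setminus\Sigma$ is at least $G-C$. Consequently
\begin{equation}\label{eq:drift}
 \frac{|\Delta'(x_i)|\,|P_i^0(\mu)|^2}{|\Delta(\mu)|}
 \le C\eps^2\exp\int_\Sigma\frac{|a-\lambda|}{|a-\mu|^2}\,da
 \le Ce^{-G}.
\end{equation}

Next, $w_jd_j=z_j^{\pm1}e^{-B_j}$ for $j\in\cR$, where
\[
 B_j=A_j+\int_{I_j}\sgn(a-\lambda)
 \left(\frac1{a-\mu}-\frac1{a-x_i}\right)da.
\]
Put $s=|a-\lambda|$. If $a-\lambda$ and $a-x_i$ have the same sign, then
$\lambda$ lies between $x_i$ and $a$, because $x_i\notin H$. So the
integrand of $\Rea B_j$ is at least
\[
 \frac1{2s}+\frac s{s^2+\eps^2}-\frac1{s+d_0}\ge\frac1{4s}
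 \qquad\text{if }\eps\le d_0/8.
\]
For the last inequality, use $s/(s^2+\eps^2)\ge4/(5s)$ when $s\ge2\eps$,
and $1/d_0\le1/(4s)$ when $s<2\eps$. Lemma~\ref{lem:var} thus applies
with $\kappa_j=C_1\int_{I_j}|a-\mu|^{-1}da$ and $c=1/(4C_1)$, where $C_1$
depends only on $H$ and $\Lambda$. It gives
\[
 \E\log^2\left|\frac{D(wd)}{D(w)}\right|\le C\log(1/\eps).
\]
Outside an event of probability at most $C\log(1/\eps)G^{-2}$, these
ratios have modulus at most $e^{G/4}$ for all leads and both values of
$\mu$. Then \eqref{eq:complex} and \eqref{eq:expand}--\eqref{eq:drift}
give $t_2(T)\le C\eps(\eps+e^{-G/2})$. On the exceptional event use
\eqref{eq:defect1}. Since $G\le C\log(1/\eps)$, both $\eps$ and
$e^{-G/2}$ are at most $C\log(1/\eps)G^{-2}$. This proves
\eqref{eq:defect2}.
\end{proof}

\section{Replacement of the spectral bands}\label{sec:replace}
Let $H$ and $\Lambda$ be as above, and let $\Sigma_n\subset H$ be band
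sets with $\one_{\Sigma_n}\rightharpoonup\theta$ weak-$*$ in
$L^\infty(H)$.

\begin{prop}\label{prop:minors}
The principal minors of the matrices $S_{\Sigma_n}$ converge jointly in
law, and their limit law depends only on $\theta$ and $\Lambda$.
\end{prop}
\begin{proof}
Let $f$ be a polynomial in the principal minors and their conjugates.
Since the minors are bounded, it suffices to prove
\begin{equation}\label{eq:goal}
 \E f(S_{\Sigma_n})-\E f(S_{\Sigma_n'})\longrightarrow0
\end{equation}
for any second sequence $\Sigma_n'\subset H$ with the same weak limit.

Divide $H$ into cells $H_1,\dots,H_L$ of length $\eps/3$. By
Remark~\ref{re:gap} and \eqref{eq:minor}, we may assume that no band
contains an endpoint of a cell. Let $\Sigma_n^l$ agree with $\Sigma_n'$
on the first $l$ cells and with $\Sigma_n$ on the others. For each $l$,
these sets have the weak limit $\theta$.

Fix $l$, and let $J$ be the union of $H_l$ and its neighboring cells.
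The sets $\Sigma_n^{l-1}$ and $\Sigma_n^l$ have the same bands outside
$J$, and we give these bands the same phases. Conditionally on those
phases, the two scattering matrices represent the contractions $T_n$
and $T_n'$ obtained by setting the phases in $J$ to zero. This is the
mean value property on the polydisk. We claim that
\begin{equation}\label{eq:TT}
 \E\|T_n-T_n'\|^2\longrightarrow0.
\end{equation}

To prove this, put
\[
 h_n(\xi)=\frac12\int_{H_l}
 \frac{\one_{\Sigma_n'}(b)-\one_{\Sigma_n}(b)}{\xi-b}\,db.
\]
This function and its derivative tend to zero uniformly on
$(H\setminus J)\cup\Lambda$. By \eqref{eq:U}, the replacement multiplies
$U_{jk}$ by $e^{h_n(q_j)-h_n(p_k)}$ for the leads and the bands outside
$J$. By \eqref{eq:S}, the Taylor coefficients of the two contractions
in the remaining phases satisfy
\[
 \widehat T_n'(\nu)=\exp\Bigl(\sum_j\nu_j(h_n(q_j)-h_n(p_j))\Bigr)
 M_n\widehat T_n(\nu)M_n',
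\]
where the diagonal matrices $M_n,M_n'$ tend to the identity. The
exponent is $o(1)\,\nu\cdot K$, where $\nu\cdot K=\sum_j\nu_jK_j$. So the
part of \eqref{eq:TT} coming from $\nu\cdot K\le R$ tends to zero for
each fixed $R$.

For the other coefficients, \eqref{eq:minor} shows that $\det S$ is a
ratio of two affine functions of $z_j$. Its winding number in $z_j$ is
at most one, and hence
\[
 \sum_\nu\nu_j\|\widehat S(\nu)\|_2^2
 =\E\Tr(S^*z_j\partial_{z_j}S)
 =\E\,z_j\partial_{z_j}\log\det S\le1.
\]
The coefficients of $T_n$ and $T_n'$ are among those of the
corresponding matrices $S$. For each of them, the squared norms of the
coefficients with $\nu\cdot K>R$ therefore have sum at most $|H|/R$.
This proves \eqref{eq:TT}.

Apply Lemma~\ref{lem:represent} conditionally, and then
Proposition~\ref{prop:defect}. For every $a_0\in H_l$ we obtain
\[
 \limsup_{n\to\infty}
 \bigl|\E f(S_{\Sigma_n^l})-\E f(S_{\Sigma_n^{l-1}})\bigr|
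 \le C\eps\,w_\eps(a_0),
\]
where $C$ does not depend on $\eps$ or $l$, and
\[
 w_\eps(a_0)=\min\left\{
 \frac1\eps\int_{H\cap[a_0-\eps,a_0+\eps]}(1-\theta),\ \
 \log\frac1\eps\left(\int_H\frac{1-\theta(a)}{|a-a_0|+\eps}\,da\right)^{-2}
 \right\}.
\]
Average over $a_0\in H_l$ and sum over $l$. The upper limit of the
modulus of the difference in \eqref{eq:goal} is at most
$C\int_Hw_\eps$.

We have $0\le w_\eps\le2$. Let $a_0$ be a Lebesgue point of $\theta$ in
the interior of $H$. If $\theta(a_0)=1$, the first entry of the minimum
tends to zero as $\eps\to0$. If $\theta(a_0)<1$, integration by parts
gives
\[
 \int_H\frac{1-\theta(a)}{|a-a_0|+\eps}\,da
 =\bigl(2(1-\theta(a_0))+o(1)\bigr)\log\frac1\eps,
\]
so the second entry tends to zero. Dominated convergence proves
\eqref{eq:goal}.
\end{proof}

\begin{prop}\label{prop:compact}
Fix $\lambda_*>\max H$ and put $E_n=\Sigma_n\cup[\lambda_*,\infty)$. Then
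$u_{E_n}$ converges in law in $C^\infty_{\rm loc}(\R^2)$.
\end{prop}
\begin{proof}
Write $\Psi_n=\Psi_{\Sigma_n}$ and $y_0=\min_H\gamma_*>0$. By
\eqref{eq:var} and Cauchy's estimates, for $r\ge1$ and
$\gamma,\eta_1,\dots,\eta_r\in C(H)$ with $\Rea\gamma\ge y_0/2$,
\begin{equation}\label{eq:jets}
 \bigl(\E|\partial_{\eta_1}\cdots\partial_{\eta_r}
 \Psi_n(\gamma)|^2\bigr)^{1/2}\le C_r\prod_i\|\eta_i\|_\infty,
\end{equation}
uniformly in $n$.

Choose distinct points $\nu_1,\dots,\nu_r<\min H$, and set
$e_i(a)=(a-\nu_i)^{-2}$. For small $h>0$, take as leads
$\Lambda_i=[\nu_i,\nu_i+h]$, $1\le i\le r$, together with
$[\lambda_*,\lambda_*+1/h]$. Then $\gamma_\Lambda=\gamma_*+O(h)$ and
$2\gamma_{\Lambda_i}=he_i+O(h^2)$ in $C(H)$. For
$A\subset\{1,\dots,r\}$, put
\[
 X_{n,A}=\Psi_n(\gamma_\Lambda-2\gamma_{\Lambda_A})-\Psi_n(\gamma_\Lambda).
\]
The prefactor in \eqref{eq:minor} has a positive limit as $n\to\infty$.
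By Proposition~\ref{prop:minors}, the variables $e^{X_{n,A}}$ converge
jointly in law for fixed $h$. By \eqref{eq:jets}, $X_{n,A}=O(h)$ in mean
square. So, with probability $1-O(h^2)$, each $X_{n,A}$ is the value at
$e^{X_{n,A}}$ of a fixed continuous function that agrees with the
principal logarithm near $1$. Also, for $A\ne\varnothing$,
\[
 h^{-|A|}\sum_{A'\subset A}(-1)^{|A'|}X_{n,A'}
 =\Bigl(\prod_{i\in A}\partial_{e_i}\Bigr)\Psi_n(\gamma_*)+O(h)
\]
in mean square, uniformly in $n$. The family of derivatives on the
right is thus approximated in probability, uniformly in $n$, by
families that converge in law. Hence it converges in law.

When $\nu$ ranges over any open interval to the left of $H$, the
functions $(a-\nu)^{-2}$ span a dense subspace of $C(H)$. Indeed, a
measure annihilating them has a constant, hence zero, Cauchy transform.
Use disjoint intervals for the different differentiations, and apply
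\eqref{eq:jets}. It follows that every finite family of derivatives of
$\Psi_n$ at $\gamma_*$, of order at least one and in arbitrary
directions, converges in law.

By \eqref{eq:uE}, $u_{E_n}=|\Sigma_n|-\lambda_*+2\Rea F_n$, where
\[
 F_n(t,x)=\partial_{\one}\Psi_n\bigl(\gamma_*-i(x+2ta)\bigr)
\]
and $\one$ is the constant direction. The functions $F_n$ are
holomorphic on a fixed complex neighborhood of $\R^2$, and
\eqref{eq:jets} bounds them there in mean square. Their laws are
therefore tight in the space of holomorphic functions. Their Taylor
coefficients at the origin converge jointly in law, so the limit law is
unique.
\end{proof}

\section{Removal of the spectral cutoffs}\label{sec:cutoff}
For a finite-band set $E$, put $v_E=\partial_{\one}\Psi_\Sigma(\gamma_*)$.
This is a power series in $z$ without constant term, and
$u_E(0,0)=m(\one_E)+2\Rea v_E$. Moreover
\begin{equation}\label{eq:V}
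 \E|v_E|^2=V(E):=\tfrac12\bigl(e(\one_E)-m(\one_E)^2\bigr).
\end{equation}
For commensurate widths this follows from \eqref{eq:trace}, and in
general by continuity in the endpoints.

When two finite-band sets share a band, we give it the same phase in
both. Its phase then evolves in the same way in $t$ and $x$, so the two
solutions are jointly stationary.

\begin{lemma}\label{lem:cutoff}
Let $E=\Sigma\cup[\lambda_*,\infty)$ be a finite-band set.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $E^+=E\cup[c,\infty)$, then
$\E|v_E-v_{E^+}|^2\le V(E)-V(E^+)$.
\item If $c\notin E$ and $E^-=E\cap[c,\infty)$, then
\[
 \E|v_E-v_{E^-}|^2\le V(E^-)-V(E)
 +2\int_\Sigma(c+\lambda_*-2a)_+\,da.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma'$ be a union of bands of $\Sigma$. By \eqref{eq:tau}, setting
the other phases to zero transforms $v_E$ into
$\partial_{\one}\Psi_{\Sigma'}(\gamma_{E\setminus\Sigma'})$. Increasing a
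real function $\gamma$ multiplies each Taylor coefficient of
$\partial_{\one}\Psi_{\Sigma'}(\gamma)$ by a number in $[0,1]$. We shall
use $(1-r)^2\le1-r^2$ for $r\in[0,1]$.

In (i), let $\Sigma'$ be the union of the bounded bands of $E^+$, which
are also bands of $E$. Since
$\gamma_{E^+\setminus\Sigma'}\ge\gamma_{E\setminus\Sigma'}$, each Taylor
coefficient of $v_{E^+}$ is the corresponding coefficient of $v_E$ times
a number in $[0,1]$. Now \eqref{eq:V} proves (i).

In (ii), let $\E'$ denote averaging over the phases of the bands below
$c$, and put $\delta=\E|v_E-\E'v_E|^2$. The coefficients of $\E'v_E$ are
those of $v_{E^-}$ times numbers in $[0,1]$. By orthogonality,
\[
 \E|v_E-v_{E^-}|^2\le\delta+V(E^-)-\E|\E'v_E|^2=V(E^-)-V(E)+2\delta.
\]
It remains to prove
\begin{equation}\label{eq:delta}
 \delta\le\int_\Sigma(c+\lambda_*-2a)_+\,da.
\end{equation}

In this proof put $\Delta=(\mu-\lambda_*)\prod_{j\le N}(\mu-p_j)(\mu-q_j)$,
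so that $\Delta'(p_j)>0>\Delta'(q_j)$. We look for a polynomial
\[
 P(\mu)=\Bigl(1+\sum_j\frac{c_j}{\mu-q_j}\Bigr)\prod_j(\mu-q_j)
 \quad\text{with}\quad
 \frac{P(q_j)}{|\Delta'(q_j)|^{1/2}}=z_j\frac{P(p_j)}{|\Delta'(p_j)|^{1/2}}.
\]
These conditions are $(1-W)(c_j)=(\rho_j)$, where
\[
 \rho_j=-z_jK_je^{-[I_j,E\setminus I_j]},\qquad
 W_{jk}=\frac{\rho_j}{p_j-q_k}.
\]
Cauchy's formula gives $\det(1-W)=\tau_\Sigma(z;\gamma_*)$, so $P$ is
holomorphic in $z$ near the closed polydisk. Every entry in row $j$ of
$\diag(p)W-W\diag(q)$ equals $\rho_j$. Multiplying this matrix by
$(1-W)^{-1}$ and taking the trace gives
\[
 \sum_jc_j=-\sum_jK_j\bigl(W(1-W)^{-1}\bigr)_{jj}=-v_E.
\]

The residue theorem for $PP^\#/\Delta$ yields
\begin{equation}\label{eq:unit}
 \sum_j(1-|z_j|^2)\frac{|P(p_j)|^2}{\Delta'(p_j)}\le1
 \qquad\text{for }|z_j|\le1.
\end{equation}
By Cramer's rule, both $P(p_j)\det(1-W)$ and $P(q_j)\det(1-W)$ are affine
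in $z_j$. The second is a constant multiple of $z_j$ times the first, so
the first does not depend on $z_j$. For fixed values of the other phases
we thus have $P(p_j)=b/(1-sz_j)$ with $|s|<1$. Taking $z_j=\bar s$ in
\eqref{eq:unit} gives $|b|^2/(1-|s|^2)\le\Delta'(p_j)$. The left side is
the average of $|P(p_j)|^2$ over $|z_j|=1$. Hence
\begin{equation}\label{eq:one}
 \E|P(p_j)|^2\le\Delta'(p_j).
\end{equation}

The polynomial $R=P-\E'P$ has degree at most $N-1$, and its coefficient
of that degree is $\E'v_E-v_E$. Put $\phi(\mu)=(\mu-c)(\mu-\lambda_*)$.
The residue theorem for $\phi RR^\#/\Delta$ gives
\[
 \delta=\sum_j\bigl(\phi(p_j)A_j-\phi(q_j)B_j\bigr),\qquad
 A_j=\frac{\E|R(p_j)|^2}{|\Delta'(p_j)|},\quad
 B_j=\frac{\E|R(q_j)|^2}{|\Delta'(q_j)|}.
\]
For a band above $c$, one has $A_j=B_j$. For a band below $c$, one has
$\E'P(q_j)=0$. Then $B_j=\E|P(p_j)|^2/\Delta'(p_j)\ge A_j$, and
$\phi(p_j)>0$. In both cases $B_j\le1$ by \eqref{eq:one}. Therefore
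$\delta\le\sum_j(\phi(p_j)-\phi(q_j))_+$, which implies \eqref{eq:delta}.
\end{proof}

\begin{prop}\label{prop:limit}
If $\one_{E_n}\to\theta$ in $\cD$, then $\G_{E_n}$ converges in $\cS$ to a
limit $\G_\theta$ depending only on $\theta$. The space-time laws of
$u_{E_n}$ also converge in $W_2$ on
$L^2(\R^2,dt\,dx/\pi^2(1+t^2)(1+x^2))$. The map $\theta\mapsto\G_\theta$
is continuous.
\end{prop}
\begin{proof}
For large $c'>0$ and $c<0$, put
\[
 E_n'=\bigl(E_n\cap(-\infty,c']\bigr)\cup[c'+c'^{-2},\infty),\qquad
 E_n''=E_n'\cap[c,\infty),
\]
discarding isolated points. By joint stationarity, the mean square
distance between two of our solutions in either weighted space equals
their mean square difference at the origin.

We have $E_n\cup[c',\infty)=E_n'\cup[c',\infty)$. The values of $m$ and
$e$ at the indicators of $E_n$, $E_n'$ and this common set differ by
amounts that tend to zero as $c'\to\infty$, uniformly in $n$. By
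Lemma~\ref{lem:cutoff}(i), so does the $W_2$ distance between the laws
of $u_{E_n}$ and $u_{E_n'}$. Now fix $c'$. By Remark~\ref{re:gap} and
Lemma~\ref{lem:cutoff}(ii), the distance between the laws of $u_{E_n'}$
and $u_{E_n''}$ tends to zero as $c\to-\infty$, uniformly in $n$.

For fixed $c$ and $c'$, Proposition~\ref{prop:compact} applies to $E_n''$
with $H=[c,c']$. The bound \eqref{eq:bound} upgrades its conclusion to
convergence in $W_2$. So the original laws form a Cauchy sequence.
Interlacing two sequences shows that the limit depends only on
$\theta$. Continuity follows by a diagonal argument from the density of
the finite-band indicators in $\cD$.
\end{proof}

\section{The density of states of a stationary field}\label{sec:dos}
Let $\cS_0$ consist of the laws in $\cS$ that are carried by the
functions of some fixed period. This set is dense in $\cS$: periodize the
restriction of the field to an interval of length $\ell$ placed uniformly
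at random around the origin, and let $\ell\to\infty$.

\begin{prop}\label{prop:dos}
There is a unique continuous map $\Theta:\cS\to\cD$ such that
$\Theta(\Q)=\int\one_{E(u)}\,d\Q(u)$ for $\Q\in\cS_0$. If $\Q$ is carried
by a bounded subset of $L^\infty$, then
$\int N_\varphi\,d\Q=\frac1{2\pi}\int\varphi\,\Theta(\Q)$ for
$\varphi\in C_c(\R)$.
\end{prop}
\begin{proof}
For a periodic potential and $c\in\R$, put
\[
 F_c^-(u)=\int_{E(u)}(c-\lambda)_+\,d\lambda,\qquad
 F_c^+(u)=\int_{\R\setminus E(u)}(\lambda-c)_+\,d\lambda.
\]
Formula \eqref{eq:trace} for $u+c$ gives
$F_c^-+F_c^+=\frac12\langle(u+c)^2\rangle$. By the Ky Fan principle,
$F_c^-(u)=\int_0^K\sum_k(c-s-\lambda_k)_+\,ds$ is convex and nondecreasing
in $u$. Replacing $u$ by $\max(u,-c)$ yields
\begin{equation}\label{eq:Fminus}
 F_c^-(u)\le\tfrac12\langle(u+c)_+^2\rangle.
\end{equation}
The functional $F_c^+(u)-\frac12\langle u^2\rangle$ is continuous and
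concave. For each $u$ there is therefore a function $g$ with
\[
 0\le F_c^+(u+h)\le F_c^+(u)+\langle gh\rangle+\tfrac12\langle h^2\rangle
 \quad\text{for all }h.
\]
The choice $h=-g$ gives $\langle g^2\rangle\le2F_c^+(u)$. It follows that
\begin{equation}\label{eq:Lip}
 \bigl|F_c^+(u)^{1/2}-F_c^+(u')^{1/2}\bigr|\le\langle(u-u')^2\rangle^{1/2}.
\end{equation}
If $|u|+|u'|\le C$ pointwise, where now $u'=\partial_xu$, then
$E(u)\subset[-C,\infty)$. In that case \eqref{eq:energy} gives
$F_c^+(u)\le C'/c$ for $c>0$, with $C'$ independent of the period.

Next, $N_\varphi$ is bounded and continuous for the topology of $\cH$ on
each bounded subset of $L^\infty$. Indeed, convergence in such a set
implies strong resolvent convergence of the Lax operators. The operator
$\one_{[0,1]}(L_0-i)^{-1}$ is Hilbert--Schmidt, so the resolvent identity
gives Hilbert--Schmidt convergence of $\one_{[0,1]}(L_u-i)^{-1}$.
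Factoring $\varphi(L_u)$ through two resolvents gives convergence of the
traces.

Now let $\Q_n\in\cS_0$ converge in $\cS$. Write $\E_n$ for expectation
under $\Q_n$ and $\theta_n=\E_n\one_{E(u)}$. Let $u^R$ be obtained by
truncating $u$ at the levels $\pm R$ and mollifying at scale $1/R$. The
maps $u\mapsto u^R$, $R\ge1$, are uniformly Lipschitz on $\cH$ and
converge pointwise to the identity. By stationarity and the
$W_2$-convergence of $\Q_n$,
\begin{equation}\label{eq:approx}
 \sup_n\E_n\langle(u-u^R)^2\rangle
 =\sup_n\E_n\|u-u^R\|_{\cH}^2\longrightarrow0\qquad(R\to\infty).
\end{equation}
For fixed $R$ and $c$, formula \eqref{eq:floquet} and the continuity of
$N_\varphi$ show that $\E_nF_c^-(u^R)$ converges. Hence so does
$\E_nF_c^+(u^R)$. By \eqref{eq:Lip} and \eqref{eq:approx}, the numbers
\[
 \E_nF_c^+(u)=\int(\lambda-c)_+(1-\theta_n)\,d\lambda
\]
converge for every $c$, and tend to zero uniformly in $n$ as
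$c\to+\infty$. By \eqref{eq:Fminus}, the numbers
$\int(c-\lambda)_+\theta_n$ tend to zero uniformly in $n$ as
$c\to-\infty$. Thus $\theta_n$ converges in $\cD$.

Since this holds for every sequence in the dense set $\cS_0$ that
converges in $\cS$, the continuous extension exists and is unique. The
last assertion follows from \eqref{eq:floquet}, because periodization
preserves an $L^\infty$ bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gas}: the thermodynamic limit}
\begin{proof}
Let $\G_\theta$ be given by Proposition~\ref{prop:limit}. Constant
sequences show that $\G_{\one_E}=\G_E$. If $E$ has commensurate widths,
then $\G_E\in\cS_0$ and $\Theta(\G_E)=\one_E$. By density and continuity,
\[
 \Theta(\G_\theta)=\theta\qquad\text{for every }\theta\in\cD.
\]
This proves injectivity, and shows that convergence of $\G_{E_n}$ implies
convergence of $\one_{E_n}$. The converse and the space-time convergence
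are contained in Proposition~\ref{prop:limit}. The weak form of
\eqref{eq:BO} is a closed condition in the weighted space, since
$|D_x|\partial_x\phi=O(|x|^{-2})$ for a test function $\phi$.
Stationarity and the two moments, given by \eqref{eq:V}, also pass to
the limit. This proves (i).

For (ii), choose $E_n=\Sigma_n\cup[0,\infty)$ with
$\Sigma_n\subset[-B,0)$ and $\one_{E_n}\to\theta$. We use three facts from
\cite[Theorems~7.1, 8.1, 9.1 and Corollary~9.2]{PT}:
\begin{itemize}
\item $\mathcal X_B$ is compact in $C^\infty_{\rm loc}$, bounded in
$L^\infty$, and contains $u_{E_n}(0)$.
\item The norming action is continuous on $\mathcal X_B$ and includes
the BO flow.
\item On a multiphase solution it acts by a fixed rotation of the
phases.
\end{itemize}
On $\mathcal X_B$ the topologies of $\cH$ and $C^\infty_{\rm loc}$ agree.
So $\G_\theta$ is carried by $\mathcal X_B$ and inherits the invariance
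of $\G_{E_n}$.

It remains to identify the density of states almost surely. We may take
$\varphi$ real. The proof of \cite[Theorem~8.1]{PT} shows that the kernel
of $\varphi(L_{u_E(0)})$ has diagonal
\[
 \frac1{2\pi}\sum_j\bigl(2\Rea\mathsf R_{jj}(x)-1\bigr)\int_{I_j}\varphi,
\]
where $\mathsf R(x)$ is the inverse of the matrix whose determinant is
$\tau_\Sigma(z;\gamma_*-ix)$. Since
$\mathsf R_{jj}=1-z_j\partial_{z_j}\log\tau_\Sigma$, this diagonal equals
\[
 \frac1{2\pi}\Bigl(\int_\Sigma\varphi
 +2\Rea\partial_\varphi\Psi_\Sigma(\gamma_*-ix)\Bigr).
\]
Convolution with the Poisson kernel at height $y$ replaces $\gamma_*$ by
$\gamma_*+y$. By \eqref{eq:var},
\[
 \int\left|\int_\R\frac{y\,N_\varphi(u(\cdot+x))}{\pi(x^2+y^2)}\,dx
 -\frac1{2\pi}\int_{\Sigma_n}\varphi\right|^2d\G_{E_n}(u)
 \le\frac{B\|\varphi\|_\infty^2}{y}.
\]
Continuity of $N_\varphi$ gives the same bound for $\G_\theta$, with
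$\int\varphi\theta$ in place of $\int_{\Sigma_n}\varphi$. By Birkhoff's
theorem, the spatial averages of $N_\varphi$ converge almost surely, and
the Poisson averages have the same limit. Letting $y\to\infty$ identifies
this limit with $\frac1{2\pi}\int\varphi\theta$.
\end{proof}

\section{Liouville measures and long-time behavior}\label{sec:therm}
For a finitely supported integer vector $r\ne0$,
Proposition~\ref{prop:GK} shows that $r\cdot\omega$ is an affine function
of the actions. Its linear part is
\begin{equation}\label{eq:twist}
 -2K\sum_j|\zeta_j|^2\sum_k\min(j,k)\,r_k.
\end{equation}
The matrix $(\min(j,k))$ is positive definite. So $r\cdot\omega$ is not
constant, even as a function of the actions indexed by the support of
$r$. The nonresonant potentials therefore contain a dense $G_\delta$
set, and the nonresonant finite-gap potentials are dense.

\subsection{Proof of Theorem~\ref{thm:therm}: generalized thermalization}
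\begin{proof}
Let $u$ be a nonresonant finite-gap potential of period $\ell$, and put
$E=E(u)$. This is a finite-band set whose widths are multiples of $K$.
The potentials $u_E(0)$ are $\ell$-periodic and satisfy $E(u_E(0))=E$.
Since $E(u)$ determines the eigenvalues $\lambda_k$, the measure $\G_E$
is carried by the isospectral torus of $u$. It is invariant under the
BO flow, which is uniquely ergodic on that torus. Hence $\G_E$ is the
Liouville measure of $u$.

On the potentials with a given period and mean, the Liouville measure
depends weakly continuously on $u$, by Proposition~\ref{prop:GK}. So does
$\G_{\Theta(\Q_u)}$, by Propositions~\ref{prop:limit}
and~\ref{prop:dos}. Density proves (i).

In (ii), the Kronecker--Weyl theorem identifies the inner limit with the
Liouville average of $f$. By (i), this is
$\int f\,d\G_{\Theta(\Q_{u_n(0)})}$. Let $n\to\infty$ and use the
continuity of both maps.

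For (iii), first fix $\ell$, and write $u=u_\ell(0)$. We claim that
$r\cdot\omega(u)$ has an absolutely continuous law for every finitely
supported $r\ne0$. Let $V_n$ be the space of real trigonometric
polynomials with mean zero and degree at most $n$. The eigenvalues are
simple, so $r\cdot\omega$ is real analytic on each affine space $u+V_n$.
It is continuous and nonconstant on the mean-zero $L^2$ potentials, by
\eqref{eq:twist}. For every $u$, it is therefore nonconstant on $u+V_n$
for some $n$. The event that this holds for a given $n$ depends only on
the modes above $n$. Conditionally on these modes, the lower modes have
a density. A nonconstant analytic function pulls null sets back to null
sets, and the claim follows.

The Riemann--Lebesgue lemma now gives
$\E[F(u)e^{itr\cdot\omega(u)}]\to0$ as $|t|\to\infty$, for every bounded
measurable $F$. Thus $(u,(e^{it\omega_k})_k)$ converges in law to $u$
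together with an independent sequence of independent uniform phases.
Rotation of the Birkhoff coordinates is jointly continuous, so (i) gives
\begin{equation}\label{eq:mixture}
 \lim_{t\to\pm\infty}\E f(u_\ell(t))
 =\E\int f\,d\G_{\Theta(\Q_{u_\ell(0)})}.
\end{equation}

It remains to show that $\Q_{u_\ell(0)}\to\Q$ in probability in $\cS$.
With a complex white noise $W$ on $(0,\infty)$, we may realize
\[
 u_\ell(0,x)=2\Rea\int_0^\infty\sigma(\xi)^{1/2}
 e^{iK\lceil\xi/K\rceil x}\,dW(\xi).
\]
As $\ell\to\infty$, this converges in mean square in $\cH$ to a field
$u_\infty$ with law $\Q$. Let $F$ be bounded and continuous on $\cH$, or
let $F=\|\cdot\|_{\cH}^2$. By stationarity and Jensen's inequality, for
each $R>0$,
\[
 \limsup_{\ell\to\infty}
 \E\left|\int F\,d\Q_{u_\ell(0)}-\int F\,d\Q\right|
 \le\E\left|\frac1R\int_0^RF(u_\infty(\cdot+x))\,dx-\int F\,d\Q\right|.
\]
The Gaussian law $\Q$ is ergodic, because its spectral measure has no
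atoms. So the right side tends to zero as $R\to\infty$. This proves the
convergence in probability, and (iii) follows from \eqref{eq:mixture}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS}
{\small \textsc{Alama Bronsard, Y., Hern\'andez, F., Staffilani, G.}
On the wave kinetic dynamics of the Benjamin--Ono equation,
{\it arXiv preprint arXiv:2612.33464,} (2026).}

\bibitem{Benjamin}
{\small \textsc{Benjamin, T. B.}
Internal waves of permanent form in fluids of great depth,
{\it Journal of Fluid Mechanics,} {\bf 29} (1967), 559--592.}

\bibitem{BGS}
{\small \textsc{Bogomolny, E., Giraud, O., Schmit, C.}
Integrable random matrix ensembles,
{\it Nonlinearity,} {\bf 24} (2011), 3179--3213.}

\bibitem{DM}
{\small \textsc{De Luca, A., Mussardo, G.}
Equilibration properties of classical integrable field theories,
{\it Journal of Statistical Mechanics,} (2016), 064011.}

\bibitem{DK}
{\small \textsc{Dobrokhotov, S. Yu., Krichever, I. M.}
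Multi-phase solutions of the Benjamin--Ono equation and their averaging,
{\it Mathematical Notes,} {\bf 49} (1991), 583--594.}

\bibitem{El}
{\small \textsc{El, G. A.}
The thermodynamic limit of the Whitham equations,
{\it Physics Letters A,} {\bf 311} (2003), 374--383.}

\bibitem{EKPZ}
{\small \textsc{El, G. A., Kamchatnov, A. M., Pavlov, M. V., Zykov, S. A.}
Kinetic equation for a soliton gas and its hydrodynamic reductions,
{\it Journal of Nonlinear Science,} {\bf 21} (2011), 151--191.}

\bibitem{EKMV}
{\small \textsc{El, G. A., Krylov, A. L., Molchanov, S. A., Venakides, S.}
Soliton turbulence as a thermodynamic limit of stochastic soliton lattices,
{\it Physica D,} {\bf 152--153} (2001), 653--664.}

\bibitem{FR}
{\small \textsc{Frank, R. L., Read, L.}
Direct and inverse scattering for the Benjamin--Ono equation,
{\it arXiv preprint arXiv:2612.41256,} (2026).}

\bibitem{GGM}
{\small \textsc{Gassot, L., G\'erard, P., Miller, P. D.}
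A proof of the soliton resolution conjecture for the Benjamin--Ono equation,
{\it arXiv preprint arXiv:2601.10488,} (2026).}

\bibitem{GK}
{\small \textsc{G\'erard, P., Kappeler, T.}
On the integrability of the Benjamin--Ono equation on the torus,
{\it Communications on Pure and Applied Mathematics,} {\bf 74} (2021),
1685--1747.}

\bibitem{GKT}
{\small \textsc{G\'erard, P., Kappeler, T., Topalov, P.}
Sharp well-posedness results of the Benjamin--Ono equation in
$H^s(\mathbb T,\mathbb R)$ and qualitative properties of its solutions,
{\it Acta Mathematica,} {\bf 231} (2023), 31--88.}

\bibitem{GGJM}
{\small \textsc{Girotti, M., Grava, T., Jenkins, R., McLaughlin, K. D. T.-R.}
Rigorous asymptotics of a KdV soliton gas,
{\it Communications in Mathematical Physics,} {\bf 384} (2021), 733--784.}

\bibitem{KLV}
{\small \textsc{Killip, R., Laurens, T., Vi\c{s}an, M.}
Sharp well-posedness for the Benjamin--Ono equation,
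{\it Inventiones mathematicae,} {\bf 236} (2024), 999--1054.}

\bibitem{LY}
{\small \textsc{Lee, T. D., Yang, C. N.}
Statistical theory of equations of state and phase transitions. II.
Lattice gas and Ising model,
{\it Physical Review,} {\bf 87} (1952), 410--419.}

\bibitem{Lindeberg}
{\small \textsc{Lindeberg, J. W.}
Eine neue Herleitung des Exponentialgesetzes in der
Wahrscheinlichkeitsrechnung,
{\it Mathematische Zeitschrift,} {\bf 15} (1922), 211--225.}

\bibitem{Lloyd}
{\small \textsc{Lloyd, P.}
Exactly solvable model of electronic states in a three-dimensional
disordered Hamiltonian: non-existence of localized states,
{\it Journal of Physics C,} {\bf 2} (1969), 1717--1725.}

\bibitem{MPS}
{\small \textsc{Mello, P. A., Pereyra, P., Seligman, T. H.}
Information theory and statistical nuclear reactions. I,
{\it Annals of Physics,} {\bf 161} (1985), 254--275.}

\bibitem{Moll}
{\small \textsc{Moll, A.}
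Finite gap conditions and small dispersion asymptotics for the classical
periodic Benjamin--Ono equation,
{\it Quarterly of Applied Mathematics,} {\bf 78} (2020), 671--702.}

\bibitem{Ono}
{\small \textsc{Ono, H.}
Algebraic solitary waves in stratified fluids,
{\it Journal of the Physical Society of Japan,} {\bf 39} (1975), 1082--1091.}

\bibitem{PT}
{\small \textsc{Pan, H.-Y., Tian, S.-F.}
Soliton resolution conjecture and soliton gases for the Benjamin--Ono
equation with infinite-order multisolitons in the sharp well-posedness space,
{\it arXiv preprint arXiv:2610.38198,} (2026).}

\bibitem{RDYO}
{\small \textsc{Rigol, M., Dunjko, V., Yurovsky, V., Olshanii, M.}
Relaxation in a completely integrable many-body quantum system,
{\it Physical Review Letters,} {\bf 98} (2007), 050405.}

\bibitem{Suret}
{\small \textsc{Suret, P., Randoux, S., Gelash, A., Agafontsev, D.,
Doyon, B., El, G.}
Soliton gas: theory, numerics, and experiments,
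{\it Physical Review E,} {\bf 109} (2024), 061001.}

\bibitem{Tz}
{\small \textsc{Tzvetkov, N.}
New non degenerate invariant measures for the Benjamin--Ono equation,
{\it arXiv preprint arXiv:2304.10165,} (2023).}

\bibitem{Wang}
{\small \textsc{Wang, Y.}
Global well-posedness of the Benjamin--Ono equation with non-decaying
initial data,
{\it arXiv preprint arXiv:2612.39474,} (2026).}

\bibitem{Z71}
{\small \textsc{Zakharov, V. E.}
Kinetic equation for solitons,
{\it Soviet Physics JETP,} {\bf 33} (1971), 538--541.}

\bibitem{Z09}
{\small \textsc{Zakharov, V. E.}
Turbulence in integrable systems,
{\it Studies in Applied Mathematics,} {\bf 122} (2009), 219--234.}

\end{thebibliography}
\end{document}
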